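\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}

\title{Topological expansion for Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Is property (T) enough to make the finite covers of a complex into two-dimensional topological expanders? We show that it is, and we prove a corresponding waist inequality in codimension two for all continuous maps.
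\end{abstract}
\maketitle
\tableofcontents

\section{Large fibres}

Let $K$ be a finite connected simplicial complex whose fundamental group $\Gamma$ has Kazhdan's property (T), and let $X \rightarrow K$ be a connected cover of finite degree $N$. It goes back to Margulis \cite{Margulis} that the $1$-skeleta of these covers are expander graphs. In particular, every continuous map $X \rightarrow \R$ has a fibre that meets at least $cN$ edges, where $c>0$ depends only on $K$. One may think of $\Gamma = \SL_3(\Z)$ and its congruence covers.

We shall see that the same hypothesis controls continuous maps to the \emph{plane}.

\subsection{} \label{earlier}
Following Gromov \cite{Gromov2}, one calls a family of finite $2$-complexes a family of \emph{topological expanders} if every continuous map from one of them to $\R^2$ has a fibre meeting a fixed proportion of the triangles. The Riemannian counterpart is a \emph{waist inequality} \cite{Gromov1}, which asks for a fibre whose size is proportional to the volume. Two earlier results are closest to ours.

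\medskip
1. (Kaufman, Kazhdan and Lubotzky \cite{KKL}; see Evra and Kaufman \cite{EK} for higher dimensions.) Topological expanders of bounded degree exist, as Gromov had asked: one takes the $2$-skeleta of suitable $3$-dimensional Ramanujan complexes. The proof uses the extra dimension, as well as strong expansion of the links with coefficients in $\F_2$. For maps that are affine on simplices, examples had been found before in \cite{FGLNP}.

2. (Bader and Sauer \cite{BS}.) Let $M$ be a closed Riemannian $n$-manifold with Kazhdan fundamental group. Every sufficiently regular map from a connected finite cover $M'$ to $\R^2$ has a fibre of $(n-2)$-volume at least $c \, \vol(M')$. Behind this lies an isoperimetric inequality for integral cochains in the $\ell^1$-norm. See also \cite{FL} for locally symmetric spaces.

\medskip
The second result assumes only property (T), but it does not give topological expansion, because volume and the $\ell^1$-norm count with multiplicity. A map that folds one small ball over itself many times has fibres of enormous volume inside that ball. To our knowledge it has remained open whether property (T) forces some fibre to \emph{visit} a fixed proportion of the space.

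\begin{thm} \label{overlap}
Let $K$ be a finite connected simplicial complex of pure dimension $2$ whose fundamental group has property {\rm (T)}. There is $c>0$ such that, for every connected cover $X \rightarrow K$ of finite degree $N$ and every continuous $f : X \rightarrow \R^2$, some fibre of $f$ meets at least $cN$ closed triangles of $X$.
\end{thm}

There is no condition on the links of $K$, and the covers need not be normal.

\subsection{}
For a subset $Z$ of a Riemannian $n$-manifold, put
$$\HC(Z) = \inf \sum_i r_i^{n-2},$$
the infimum being over countable coverings of $Z$ by open balls of radii $r_i \leq 1$. This is the Hausdorff content at unit scale. It is at most a dimensional constant times the $(n-2)$-dimensional Hausdorff measure of $Z$. It is also at most the number of unit balls needed to cover $Z$.

\begin{thm} \label{waist}
Let $M$ be a closed connected Riemannian manifold of dimension $n \geq 3$ whose fundamental group has property {\rm (T)}. There is $c>0$ such that, for every connected finite cover $M'$ of $M$ and every continuous $f: M' \rightarrow \R^2$, there is $y \in \R^2$ with
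$$\HC(f^{-1}(y)) \geq c \, \vol(M').$$
\end{thm}

This strengthens the theorem of Bader and Sauer in two ways. The lower bound for the Hausdorff measure of a fibre now holds for all continuous maps. Moreover, the $1$-neighbourhood of the same fibre fills a fixed proportion of $M'$, which a bound on volume does not imply even for analytic maps.

\medskip
\noindent
{\em Examples.} The theorems apply when the fundamental group is $\SL_k(\Z)$ with $k \geq 3$, or $\Aut(F_k)$ with $k \geq 6$, and they apply to closed quaternionic hyperbolic manifolds of real dimension at least $8$; see \cite{BHV, KKN}. In general $\R^2$ cannot be replaced by $\R^3$, and property (T) cannot be replaced by expansion of the $1$-skeleta (\S \ref{sharp}).

\subsection{}
Both theorems come from an isoperimetric inequality that ignores multiplicities. For a cochain $u$, let $|u|$ be the \emph{number of simplices on which $u$ is nonzero}.

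\begin{thm} \label{cofill}
Let $K$ be a finite connected simplicial complex whose fundamental group has property {\rm (T)}. There is $C>0$ such that, for every connected cover $X \rightarrow K$, finite or infinite, and every square-summable $u \in C^1(X;\R)$, there is $w \in C^0(X;\R)$ with
\begin{equation} \label{cofilleq}
|u - dw| \leq C \, |du|.
\end{equation}
\end{thm}

For finite covers, this says that they are coboundary expanders in the sense of \cite{LM, Gromov2}, with real coefficients and the Hamming norm. The statement over $\Z$ follows (\S \ref{periods}). For the universal cover, we deduce that a finitely presented Kazhdan group with vanishing second $L^2$-Betti number has $H^2(\Gamma; \Z\Gamma) = 0$ (Corollary \ref{infinity}).

\subsection{}
Here is the idea of the proof. We replace $|u|$ by the energy $\sum_e 2(1 - \exp(-u(e)^2))$, and let $\cE(u)$ be the infimum of the energies of the cochains $u - dw$. Property (T) shows that $\cE(u)$ cannot lie between a large multiple of $|du|$ and a small multiple of $N$. Now rescale $u$ by $\theta > 0$. This does not change $|du|$, whereas $\cE(\theta u)$ moves continuously and starts from $0$. So $\cE(\theta u)$ never crosses the forbidden interval, and as $\theta \rightarrow \infty$ the energy counts the support.

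Several of the tools are borrowed. We use property (T) through Ozawa's sum of squares identity \cite{Ozawa}. The Gaussian kernel is Schoenberg's \cite{Schoenberg}, and it enters as in Delorme's proof that Kazhdan groups have no first cohomology \cite{Delorme}. Averaging along an approximate action of a Kazhdan group appears in the work of Fisher and Margulis \cite{FM}, and playing a continuous deformation against property (T) is a theme of Popa's \cite{Popa}. The passage from isoperimetry to large fibres is Gromov's \cite{Gromov2}; see also \cite{DKW}. To handle Hausdorff content we perturb the $2$-skeleton at random, in the spirit of Federer and Fleming \cite{FF}, and treat all fibres at once by the Lov\'asz local lemma.

\subsection{Organization of the paper.}

In \S \ref{cochains} we fix notation and treat the elementary case of degree $0$.

\S \ref{heat} attaches a heat flow to a real $1$-cochain and estimates its energy. \S \ref{proofcofill} uses this flow to prove Theorem \ref{cofill}.

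\S \ref{sweep} and \S \ref{riemann} prove Theorems \ref{overlap} and \ref{waist}. They use only the statement of Theorem \ref{cofill}, not its proof.

\S \ref{examples} contains examples, counterexamples, and the application to the universal cover. Some problems left open are listed in \S \ref{questions}.

\section{Cochains, supports, and words in a free group} \label{cochains}

Throughout, $K$ is a finite connected complex, $\Gamma = \pi_1(K)$ has property (T), and $X \rightarrow K$ is a connected cover of degree $N \leq \infty$. Only the $2$-skeleton of $K$ matters. Cochains are real unless we say otherwise. Until \S \ref{riemann}, all constants depend only on $K$.

\subsection{} \label{degree0}
Suppose that $N$ is finite. By Margulis' theorem there is $c_0 > 0$ such that every set $A$ containing at most half of the vertices of $X$ is left by at least $c_0 \# A$ edges. Let $w$ be a $0$-cochain and let $a$ be its most frequent value. Every other level set of $w$ contains at most half of the vertices, and $dw$ is nonzero on each edge leaving it. Summing over these level sets gives
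\begin{equation} \label{cofill0}
|w - a| \leq \frac{2}{c_0} \, |dw|.
\end{equation}
Theorem \ref{cofill} is the analogue of \eqref{cofill0} one degree higher.

\medskip
\noindent
{\em Example.} To see what has to be excluded, drop property (T) for a moment and consider a torus triangulated as a $k \times k$ grid. Join two triangles at distance about $k/2$ by a path in the dual graph, and let $u$ be the intersection number with this path. Then $|du| = 2$. But the first triangle is separated from the second by about $k/4$ disjoint loops, and $u - dw$ must be nonzero somewhere on each of them.

\subsection{} \label{periods}
Let $A$ be a set of edges. A $1$-cochain $u$ differs by a coboundary from a cochain supported in $A$ if and only if $u$ has sum zero along every closed edge path that avoids $A$. Indeed, in that case we obtain $w$ by integrating $u$ on each component of the graph that remains when the edges of $A$ are deleted. If $u$ is integral, then $w$ can be taken integral.

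\subsection{} \label{words}
Choose a maximal tree in $K$, and orient the set $S$ of remaining edges. Let $F$ be the free group on $S$. Then $\Gamma = F/\Lambda$, where $\Lambda$ is normally generated by the boundary words of the triangles of $K$. For $r \in \Lambda$, let $\mathrm{area}(r)$ be the least number of conjugates of these words and their inverses whose product is $r$.

Let $V$ be the set of lifts of the tree to $X$, so that $\# V = N$. For $v \in V$ and $s \in S$, exactly one lift of $s$ starts in $v$. We call it $(v,s)$, and write $vs$ for the lift of the tree in which it ends. This defines a transitive right action of $F$ on $V$, trivial on $\Lambda$.

Subtracting a coboundary, we can make any $1$-cochain $u$ vanish on all lifts of the tree. This preserves square-summability. \emph{In \S \ref{heat} and \S \ref{proofcofill}, all $1$-cochains are normalized in this way.} The coboundaries that respect the normalization come from functions $w : V \rightarrow \R$, by $dw(v,s) = w(vs) - w(v)$.

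For $g \in F$, let $u(v,g)$ be the sum of $u$ along the lift of $g$ that starts in $v$. Thus
\begin{equation} \label{cocycle}
u(v,gh) = u(v,g) + u(vg,h).
\end{equation}
If $r$ is the boundary word of a triangle, the numbers $u(v,r)$ are, up to sign, the values of $du$ on the lifts of that triangle. By \eqref{cocycle}, the map $r \mapsto u(v,r)$ is additive on $\Lambda$, and $u(v, grg^{-1}) = u(vg,r)$ for $r \in \Lambda$. Therefore
\begin{equation} \label{area}
\# \{ v \in V : u(v,r) \neq 0 \} \leq \mathrm{area}(r) \, |du| \qquad (r \in \Lambda).
\end{equation}

\section{A heat flow twisted by a real cochain} \label{heat}

\subsection{}
Let $\cH$ be the real Hilbert space $L^2(\R)$, and let $\lambda_a$ be translation by $a \in \R$. Define a smooth curve $\gamma : \R \rightarrow \cH$ by
$$\gamma(a)(x) = (4/\pi)^{1/4} \exp(-2(x-a)^2).$$
Then $\lambda_a \gamma(b) = \gamma(a+b)$ and $\langle \gamma(a), \gamma(b) \rangle = e^{-(a-b)^2}$. Differentiating the second identity gives
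\begin{equation} \label{derivs}
\| \gamma(a) \| = 1, \qquad \| \gamma'(a) \| = \sqrt{2}, \qquad \| \gamma''(a) \| = \sqrt{12}.
\end{equation}
Put $\rho(a) = 2(1 - e^{-a^2})$. Then $\| \gamma(a) - \gamma(b) \|^2 = \rho(a-b)$, and $\rho(a) \leq 2 \min(1, a^2)$. The \emph{energy} of a $1$-cochain $u$ is
$$E(u) = \sum_{v \in V, \, s \in S} \rho(u(v,s)).$$

\subsection{} \label{rep}
For the rest of this section, fix $u$ with $E(u)$ and $|du|$ finite. We let $F$ act on functions $\xi : V \rightarrow \cH$ by
$$(\pi(g) \xi)(v) = \lambda_{-u(v,g)} \, \xi(vg).$$
This is an action by \eqref{cocycle}. It is isometric both for the supremum norm and for the $\ell^2$-norm $\| \cdot \|_2$. It need not factor through $\Gamma$, but \eqref{area} limits its failure to do so. Put
$$\Delta = \sum_{s \in S} (2 - s - s^{-1}) \in \R[F], \qquad Q(\xi) = \sum_{s \in S} \| \pi(s) \xi - \xi \|_2^2.$$
The constant function $\xi_0 = \gamma(0)$ has $Q(\xi_0) = E(u)$.

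\subsection{}
Write $a \mapsto a^*$ for the linear involution of a real group ring that inverts group elements. Ozawa's theorem \cite{Ozawa} is the following. Let $\mu$ be a finitely supported symmetric probability measure whose support generates $\Gamma$. Then $\Gamma$ has property (T) if and only if $(1-\mu)^2 - \kappa' (1 - \mu)$ is a finite sum of elements $a^* a$ of $\R[\Gamma]$, for some $\kappa' > 0$.

The image of $\Delta$ in $\R[\Gamma]$ is a multiple of such an element $1-\mu$. The kernel of $\R[F] \rightarrow \R[\Gamma]$ is spanned by the elements $gr - g$ with $r \in \Lambda$. Lifting Ozawa's identity, we therefore obtain $\kappa > 0$ and an identity in $\R[F]$,
\begin{equation} \label{sos}
\Delta^2 - \kappa \Delta = \sum_j a_j^* a_j + \sum_l c_l \, (g_l r_l - g_l),
\end{equation}
where both sums are finite, $c_l \in \R$, $g_l \in F$ and $r_l \in \Lambda$. Applying the trivial representation shows that the coefficients of each $a_j$ add up to zero. We fix \eqref{sos} once and for all, and put
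$$C_0 = 2 \sum_l |c_l| \, \mathrm{area}(r_l).$$

The permutation representation $\ell^2(V)$ does factor through $\Gamma$, so $\Delta^2 \geq \kappa \Delta$ there. Hence, for $\varphi \in \ell^2(V)$,
\begin{equation} \label{poincare}
\kappa \sum_{v} (\varphi(v) - \bar{\varphi})^2 \leq \sum_{v, s} (\varphi(vs) - \varphi(v))^2,
\end{equation}
where $\bar{\varphi}$ is the mean of $\varphi$ if $N$ is finite, and $\bar{\varphi} = 0$ otherwise.

\begin{lem} \label{gap}
If $\| \xi(v) \| \leq 1$ for all $v$ and $Q(\xi) < \infty$, then
$$\| \pi(\Delta) \xi \|_2^2 \geq \kappa \, Q(\xi) - C_0 |du|.$$
\end{lem}

\begin{proof}
Put $\psi(g) = \| \pi(g) \xi - \xi \|_2^2$, which is finite by the triangle inequality, and extend $\psi$ linearly to $\R[F]$. If the coefficients of $a = \sum a_g g$ add up to zero, then $\pi(a) \xi = \sum a_g (\pi(g) \xi - \xi)$ is square-summable, and
$$\| \pi(a) \xi \|_2^2 = - \frac12 \sum_{g,h} a_g a_h \, \| \pi(g) \xi - \pi(h) \xi \|_2^2 = - \frac12 \psi(a^* a).$$
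Also $Q(\xi) = - \frac12 \psi(\Delta)$. Applying $-\frac12 \psi$ to \eqref{sos} thus gives
$$\| \pi(\Delta) \xi \|_2^2 - \kappa \, Q(\xi) \geq - \frac12 \sum_l c_l \big( \psi(g_l r_l) - \psi(g_l) \big).$$
For $r \in \Lambda$, the functions $\pi(gr) \xi$ and $\pi(g) \xi$ agree at $v$ unless $u(vg, r) \neq 0$. Each $v$ contributes between $0$ and $4$ to $\psi(gr)$ and to $\psi(g)$. So \eqref{area} shows that $\psi(gr)$ and $\psi(g)$ differ by at most $4 \, \mathrm{area}(r) \, |du|$.
\end{proof}

The error term involves only the support of $du$, and not its values. This is what will allow us to rescale $u$.

\begin{lem} \label{flow}
For every $t \geq 0$ there is $\xi_t : V \rightarrow \cH$ with
$$Q(\xi_t) \leq e^{-2 \kappa t} E(u) + \frac{C_0}{\kappa} |du|, \qquad \| \xi_t - \xi_0 \|_2^2 \leq \frac{t}{2} E(u).$$
\end{lem}

\begin{proof}
In the Banach space of bounded functions $V \rightarrow \cH$, put
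$$\xi_t = e^{-t \pi(\Delta)} \xi_0 = e^{-2t \# S} \exp \Big( t \sum_{s \in S} (\pi(s) + \pi(s^{-1})) \Big) \xi_0.$$
The second expression shows that $\| \xi_t(v) \| \leq 1$ for all $v$. Since $\pi(\Delta) \xi_0$ is square-summable,
$$\xi_t - \xi_0 = - \int_0^t e^{-t' \pi(\Delta)} \pi(\Delta) \xi_0 \, dt'$$
is a differentiable curve in $\ell^2(V; \cH)$, with derivative $-\pi(\Delta) \xi_t$. So $Q(\xi_t)$ is finite, and Lemma \ref{gap} gives
$$\frac{d}{dt} Q(\xi_t) = -2 \| \pi(\Delta) \xi_t \|_2^2 \leq -2 \kappa \, Q(\xi_t) + 2 C_0 |du|.$$
The first inequality follows by integration. The second follows from the Cauchy--Schwarz inequality:
\[
\| \xi_t - \xi_0 \|_2^2 \leq t \int_0^t \| \pi(\Delta) \xi_{t'} \|_2^2 \, dt' = \frac{t}{2} \big( Q(\xi_0) - Q(\xi_t) \big). \qedhere
\]
\end{proof}

\section{An isoperimetric inequality for supports} \label{proofcofill}

The values of $\xi_t$ no longer lie on the curve $\gamma(\R)$. To recover a $0$-cochain, we project them back to it. Let $\mathcal{U} \subset \cH$ be the set of vectors at distance less than $1/40$ from $\gamma(\R)$; it is invariant under the translations $\lambda_a$.

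\begin{lem} \label{retract}
There is a map $P : \mathcal{U} \rightarrow \R$ such that $P(\lambda_a h) = P(h) + a$ and
$$\rho(P(h) - P(h')) \leq 3200 \, \| h - h' \|^2 \qquad (h, h' \in \mathcal{U}).$$
\end{lem}

\begin{proof}
Put $f_h(a) = \langle h, \gamma(a) \rangle$, and suppose that $\| h - \gamma(0) \| \leq 1/20$. We compare $f_h$ with $e^{-a^2}$, using \eqref{derivs}. On the interval $[-\frac12, \frac12]$,
$$f_h''(a) \leq (4a^2 - 2) e^{-a^2} + \frac{\sqrt{12}}{20} \leq - e^{-1/4} + \frac{\sqrt{12}}{20} < - \frac12.$$
Outside the interior of this interval, $f_h(a) \leq e^{-1/4} + \frac{1}{20} < \frac{19}{20} \leq f_h(0)$. So $f_h$ attains its maximum at a unique point $P(h)$, which lies inside the interval. By translation, this defines $P$ on all of $\mathcal{U}$, and $P(\lambda_a h) = P(h) + a$.

Let $h, h' \in \mathcal{U}$. If $\| h - h' \| \geq 1/40$, the inequality holds because $\rho \leq 2$. Otherwise, after a translation, both $h$ and $h'$ are within $1/20$ of $\gamma(0)$. Put $a = P(h)$ and $a' = P(h')$, so that $f_h'(a) = f_{h'}'(a') = 0$. Then
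$$\tfrac12 |a - a'| \leq | f_h'(a') - f_h'(a) | = | f_h'(a') - f_{h'}'(a') | \leq \sqrt{2} \, \| h - h' \|,$$
whence $\rho(a - a') \leq 2 (a - a')^2 \leq 16 \| h - h' \|^2$.
\end{proof}

\subsection{}
Define
$$\cE(u) = \inf_{w : V \rightarrow \R} E(u - dw).$$
The next proposition provides the forbidden interval. When $N = \infty$, its hypothesis means that $\cE(u)$ is finite.

\begin{prop} \label{forbidden}
There are constants $\varepsilon, C_2 > 0$ such that
$$\cE(u) < \varepsilon N \quad \Longrightarrow \quad \cE(u) \leq C_2 |du|.$$
\end{prop}

\begin{proof}
Put $C_1 = 3200 + 25600 \, \# S / \kappa$. Fix $t>0$ with $C_1 e^{-2 \kappa t} \leq \frac12$, and put $\varepsilon = 1/(3200 \, t)$. We may assume that $|du|$ is finite. We claim that if $E(u) < \varepsilon N$, then there is $w$ with
\begin{equation} \label{halve}
E(u - dw) \leq \frac12 E(u) + \frac{C_0 C_1}{\kappa} |du|.
\end{equation}
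Granting this, apply it to cochains $u - dw'$ whose energies tend to $\cE(u)$. We get $\cE(u) \leq \frac12 \cE(u) + C_0 C_1 |du| / \kappa$, so any positive $C_2 \geq 2 C_0 C_1 / \kappa$ will do.

To prove \eqref{halve}, let $\xi = \xi_t$ be as in Lemma \ref{flow}, and let $\varphi(v)$ be the distance from $\xi(v)$ to $\gamma(\R)$. Since $\varphi(v) \leq \| \xi(v) - \xi_0(v) \|$, we have $\sum_v \varphi(v)^2 \leq t E(u)/2$. In particular $\varphi \in \ell^2(V)$ and
$$\bar{\varphi} \leq \sqrt{t \varepsilon / 2} = 1/80.$$
The curve $\gamma(\R)$ is invariant under translations, so
$$| \varphi(vs) - \varphi(v) | \leq \| \lambda_{-u(v,s)} \xi(vs) - \xi(v) \|.$$
By \eqref{poincare}, then, $\kappa \sum_v (\varphi(v) - \bar{\varphi})^2 \leq Q(\xi)$. Call $v$ \emph{bad} if $\xi(v) \notin \mathcal{U}$. A bad $v$ has $\varphi(v) - \bar{\varphi} \geq 1/80$, so there are at most $6400 \, Q(\xi)/\kappa$ of them.

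Put $w(v) = 0$ if $v$ is bad, and $w(v) = P(\xi(v))$ otherwise. If neither $v$ nor $vs$ is bad, Lemma \ref{retract} gives
\begin{align*}
\rho \big( u(v,s) - dw(v,s) \big) &= \rho \big( P(\lambda_{-u(v,s)} \xi(vs)) - P(\xi(v)) \big) \\
&\leq 3200 \, \| (\pi(s) \xi)(v) - \xi(v) \|^2.
\end{align*}
Each bad element of $V$ is an end of at most $2 \# S$ edges $(v,s)$, and each such edge contributes at most $2$ to the energy. Hence $E(u - dw) \leq C_1 Q(\xi)$. Now \eqref{halve} follows from Lemma \ref{flow} and the choice of $t$.
\end{proof}

\subsection{Proof of Theorem \ref{cofill}.}
Let $u$ be square-summable and normalized as in \S \ref{words}, with $|du|$ finite. If $N$ is finite and $C_2 |du| \geq \varepsilon N$, then
$$|u| \leq N \, \# S \leq \frac{C_2 \, \# S}{\varepsilon} \, |du|,$$
and we are done. In all other cases, we claim that
\begin{equation} \label{allscales}
\cE(\theta u) \leq C_2 |du| \qquad \text{for every } \theta \geq 0.
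\end{equation}
If $N = \infty$, this is immediate from Proposition \ref{forbidden}, since $E(\theta u) \leq 2 \theta^2 \| u \|_2^2$ is finite. If $N$ is finite, the functions $\theta \mapsto E(\theta u - dw)$ are Lipschitz with a constant independent of $w$, so $\theta \mapsto \cE(\theta u)$ is continuous. It vanishes at $\theta = 0$. By Proposition \ref{forbidden} it takes no value in the nonempty open interval $(C_2 |du|, \varepsilon N)$. This proves \eqref{allscales}.

For each integer $k \geq 1$, choose $w_k$ with $E(ku - dw_k) \leq C_2 |du| + 1/k$. Let $A_k$ be the set of edges on which $ku - dw_k$ has absolute value at least $1$. Since $\rho(1) > 1$, we have $\# A_k \leq C_2 |du| + 1/k$. Along a subsequence, the indicator functions of the $A_k$ converge pointwise to that of a set $A$, and $\# A \leq C_2 |du|$.

Consider a closed edge path of length $\ell$ that avoids $A$. It avoids $A_k$ for arbitrarily large $k$. For such $k$, the sum of $ku$ along the path equals that of $ku - dw_k$, and so has absolute value at most $\ell$. Thus the sum of $u$ along the path is zero. By \S \ref{periods}, some $u - dw$ is supported in $A$. \qed

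\section{Sweeping out a complex} \label{sweep}

From now until \S \ref{examples}, the cover $X$ is finite. We increase the constant $C$ of Theorem \ref{cofill} so that it also serves in \eqref{cofill0}, and put $C_3 = 1 + 3C(1+2C)$.

The following lemma is Gromov's argument \cite{Gromov2, DKW}. We state it for a map on a product, which gives the freedom needed in \S \ref{riemann}. Simplices are closed.

\begin{lem} \label{gromov}
Let $D \subset \R^2$ be a triangulated square, and let $\Phi : D \times X \rightarrow \R^2$ be a continuous map with values in the interior of $D$. Suppose that, for each simplex $\sigma$ of $D$, there are at most $m$ simplices $\tau$ of $X$ of dimension $2 - \dim \sigma$ for which the equation $\Phi(y,x) = y$ has a solution in $\sigma \times \tau$. Then $N \leq C_3 m$.
\end{lem}

\begin{proof}
Suppose that $N > C_3 m$. The map $\Psi(y,x) = y - \Phi(y,x)$ has no zero on $\partial D \times X$, and it winds once around $0$ on each loop $\partial D \times \{x\}$. Approximate $\Psi$ by a piecewise linear map and add a small generic constant. If the perturbation is small enough, it keeps these two properties and creates no zero on a cell $\sigma \times \tau$ that had none. So we may assume that $\Psi$ has no zero on the $1$-skeleton of the product cell complex $D \times X$.

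For a $2$-cell $\sigma \times \tau$, let $I_\sigma(\tau)$ be the winding number of $\Psi$ around $0$ on $\partial(\sigma \times \tau)$. This defines a cochain $I_\sigma \in C^{2 - \dim \sigma}(X)$, and we extend the notation linearly to chains of $D$. We have $|I_\sigma| \leq m$ for each simplex $\sigma$, and $I_\sigma = 0$ if $\sigma \subset \partial D$. Winding numbers add up to zero over the boundary of a $3$-cell, and $\partial (\sigma \times \tau) = \partial \sigma \times \tau + (-1)^{\dim \sigma} \sigma \times \partial \tau$. So for edges $e$ and triangles $t$ of $D$,
\begin{equation} \label{chainmap}
I_{\partial e} = d I_e, \qquad I_{\partial t} = - d I_t, \qquad \sum_t I_t = 1.
\end{equation}
In the last identity the triangles are positively oriented, and $1$ is the constant $0$-cochain.

Let $p$ be a vertex of $D$. Joining it to $\partial D$ by an edge path, we see from \eqref{chainmap} that $I_p$ is a coboundary. By Theorem \ref{cofill} there is $U_p \in C^1(X)$ with
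$$d U_p = I_p, \qquad |U_p| \leq Cm.$$
We take $U_p = 0$ when $p \in \partial D$.

For an edge $e$ of $D$, the cochain $I_e - U_{\partial e}$ is a cocycle supported on at most $(1+2C)m$ edges. It is a coboundary, by the case $du = 0$ of Theorem \ref{cofill}. By \eqref{cofill0} there is $W_e \in C^0(X)$ with
$$d W_e = I_e - U_{\partial e}, \qquad |W_e| \leq C(1+2C)m.$$
We take $W_e = 0$ when $e \subset \partial D$.

For a triangle $t$ of $D$ we now have $d(I_t + W_{\partial t}) = 0$, so $I_t + W_{\partial t}$ is constant. It is nonzero on at most $C_3 m < N$ vertices, so it vanishes. Summing over $t$ gives $1 = - W_{\partial D} = 0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{overlap}.}
Let $m_0$ be the largest number of triangles met by a fibre of $f$. Since $X$ is pure, a fibre meets at most $3 m_0$ simplices of each dimension. Images of simplices are compact, so each $y \in \R^2$ has a neighbourhood whose preimage meets only the simplices met by $f^{-1}(y)$.

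Let $D$ be a square containing $f(X)$ in its interior, and triangulate it so finely that each simplex lies in one of these neighbourhoods. Lemma \ref{gromov}, applied to $\Phi(y,x) = f(x)$, gives $N \leq 3 C_3 m_0$. \qed

\section{Riemannian picture} \label{riemann}

We now prove Theorem \ref{waist}. A set of small content may meet every triangle of a fixed triangulation, but it misses most triangles of a randomly displaced one. We let the displacement vary with the fibre.

\subsection{} \label{displace}
Let $K$ be the $2$-skeleton of a smooth triangulation of $M$, so that $\pi_1(K) = \pi_1(M)$. Let $M' \rightarrow M$ be a connected cover of finite degree $N$, and let $X \subset M'$ be the preimage of $K$. In this section, constants may depend on $M$ and on choices made on $M$, but not on $M'$ or $f$.

Embed $M$ smoothly in some $\R^q$. Let $\Omega \subset \R^q$ be a closed ball about $0$, so small that $M + \Omega$ lies in a tubular neighbourhood of $M$. For $\omega \in \Omega$ and $x \in M$, let $\phi_\omega(x)$ be the point of $M$ nearest to $x + \omega$. Then $\phi_0$ is the identity, and $\omega \mapsto \phi_\omega(x)$ is a submersion for each $x$. Since $\Omega$ is contractible, $\phi$ lifts to a map $\phi : \Omega \times M' \rightarrow M'$ with $\phi_0$ the identity. The lift has a Lipschitz constant independent of $M'$. Moreover, for every $x \in M'$ and every ball $B \subset M'$ of radius $r$,
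\begin{equation} \label{submersion}
\vol \{ \omega \in \Omega : \phi_\omega(x) \in B \} = O(r^n).
\end{equation}
Indeed, $B$ projects into a ball of radius $r$ in $M$, and on $M$ the estimate follows from compactness and the submersion property.

\subsection{}
Let $f : M' \rightarrow \R^2$ be continuous, and suppose that $\HC(f^{-1}(y)) < \eta$ for every $y$. We must show that $N = O(\eta)$.

By compactness, an open set containing $f^{-1}(y)$ contains the preimage of a neighbourhood of $y$. Let $D$ be a square containing $f(M')$ in its interior. Cut it into a fine grid, and divide each small square by parallel diagonals. If the grid is fine enough, then
\begin{equation} \label{fine}
\HC(f^{-1}(\sigma)) < \eta \qquad \text{for every simplex } \sigma \text{ of } D.
\end{equation}

Choose independent uniform random points $\omega(p) \in \Omega$, one for each vertex $p$ of $D$, and extend them to a map $\omega : D \rightarrow \Omega$ that is affine on simplices. Put
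$$G : D \times X \rightarrow M', \qquad G(y,x) = \phi_{\omega(y)}(x).$$
Let $Z_\sigma$ be the number of simplices $\tau$ of $X$ of dimension $2 - \dim \sigma$ for which $G(\sigma \times \tau)$ meets $f^{-1}(\sigma)$.

\begin{lem} \label{expect}
There is a constant $C_4>0$ such that the expectation of each $Z_\sigma$ is at most $C_4 \eta$.
\end{lem}

\begin{proof}
Let $B \subset M'$ be a ball of radius $r \leq 1$, and let $\dim \sigma + \dim \tau = 2$. Give $\sigma \times \tau$ the metric of a product of standard simplices. For every choice of $\omega$, the restriction of $G$ to $\sigma \times \tau$ is $L$-Lipschitz, where $L$ is a constant. Fix an $r$-dense subset of $\sigma \times \tau$ with $O(r^{-2})$ points. If $G(\sigma \times \tau)$ meets $B$, then $G$ sends one of these points into the concentric ball of radius $(1+L) r$.

For fixed $y$, the vector $\omega(y)$ is a convex combination of at most three independent uniform vectors, and one of the weights is at least $1/3$. Its distribution therefore has density at most $3^q / \vol(\Omega)$. By \eqref{submersion}, the probability that $G(\sigma \times \tau)$ meets $B$ is
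$$O(r^{-2}) \cdot O(r^n) = O(r^{n-2}).$$
The maps $\phi_\omega$ move points a bounded distance, so this probability is nonzero only for a bounded number of $\tau$. It remains to sum over a covering of $f^{-1}(\sigma)$ by balls with $\sum r_i^{n-2} < \eta$, which exists by \eqref{fine}.
\end{proof}

\subsection{Proof of Theorem \ref{waist}.}
We have no bound on the number of simplices of $D$, so a union bound will not do. We use the local lemma of Erd\H{o}s and Lov\'asz \cite{EL}. It states that if each of finitely many events has probability at most $1/(4k)$, and each is independent of the family formed by all but $k$ of the others, then with positive probability none of them occurs.

By Lemma \ref{expect} and Markov's inequality, the event $Z_\sigma > 200 \, C_4 \eta$ has probability at most $1/200$. It depends only on the values of $\omega$ at the vertices of $\sigma$. A vertex of $D$ lies in at most $13$ simplices, so $\sigma$ shares a vertex with fewer than $39$ others. Hence there is a choice of $\omega$ for which $Z_\sigma \leq 200 \, C_4 \eta$ for all $\sigma$.

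Apply Lemma \ref{gromov} to $\Phi = f \circ G$. If $\Phi(y,x) = y$ has a solution in $\sigma \times \tau$, then $G(\sigma \times \tau)$ meets $f^{-1}(\sigma)$. We conclude that $N \leq 200 \, C_3 C_4 \eta$. Taking $\eta = N/(400 \, C_3 C_4)$ would be contradictory, so some fibre has content at least this large. Since $\vol(M') = N \vol(M)$, the theorem follows. \qed

\section{Examples} \label{examples}

\subsection{Symmetric topological expanders.}
Every finitely presented group is the fundamental group of a finite pure $2$-complex. So the finite quotients of any finitely presented Kazhdan group act freely, with a fixed quotient, on a family of topological expanders of bounded degree. Theorem \ref{overlap} gives this for the groups $\SL_3(\Z/m\Z)$, with $m$ arbitrary. Applied to $\Aut(F_6)$, it gives the same for an infinite family of alternating or symmetric groups, by \cite{KKN, Gilman}.

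\subsection{The limits of the theorems.} \label{sharp}

1. \emph{Expansion of the $1$-skeleta is not enough.} Let $K$ have free fundamental group of rank $2$, and map it to a wedge of two circles by a map that is an isomorphism on $\pi_1$. Each cover $X$ then maps to a graph, with fibres of bounded diameter, and these graphs can be chosen to be expanders. But a graph maps to the plane with at most two points in each fibre.

2. \emph{The plane cannot be replaced by $\R^3$.} Let $\Gamma$ be a torsion-free cocompact lattice in $\SL_3(\Q_p)$. It has property (T), and it has a finite $2$-dimensional classifying complex $K$. If $M$ is a closed manifold with fundamental group $\Gamma$, each finite cover $M'$ maps to the corresponding cover $X$ of $K$ with fibres of bounded diameter. Let $X \rightarrow \R^3$ be affine on simplices and generic. It is injective on each simplex, and no fibre meets four disjoint simplices, so its fibres have bounded cardinality. The fibres of the composite $M' \rightarrow \R^3$ are then covered by a bounded number of unit balls.

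3. \emph{Theorem \ref{cofill} fails over $\F_p$.} The principal congruence subgroup of level $p$ in $\SL_3(\Z)$ maps onto $\Z/p\Z$. The corresponding cover has a cocycle modulo $p$ that is not a coboundary. With finite coefficients there is no path $\theta u$ joining $u$ to $0$.

\subsection{The universal cover.}
We finish with an application of Theorem \ref{cofill} to an infinite cover.

\begin{cor} \label{infinity}
Let $\Gamma$ be a finitely presented group with property {\rm (T)} whose second $L^2$-Betti number vanishes. Then $H^2(\Gamma; \Z\Gamma) = 0$.
\end{cor}

\begin{proof}
Let $X$ be the universal cover of a finite $2$-complex $K$ with fundamental group $\Gamma$. A class in $H^2(\Gamma; \Z\Gamma)$ is represented by a finitely supported integral $2$-cochain $z$ on $X$ that vanishes on finite $2$-cycles. We must show that $z$ is the coboundary of a finitely supported integral $1$-cochain. Since $H_1(X;\Z) = 0$, we can at least write $z = du_0$ with $u_0$ integral.

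The vanishing of the second $L^2$-Betti number means that finite $2$-cycles span a dense subspace of the square-summable ones \cite{Luck}. So $z$ lies in the closure of the image of $d : \ell^2 C^1(X) \rightarrow \ell^2 C^2(X)$. This image is closed, by a standard argument (compare \cite{BS}). Indeed, otherwise there would be unit vectors $u_k$, orthogonal to the cocycles, with $\| du_k \|_2 \rightarrow 0$. Their ultralimit would be a nonzero harmonic $1$-cocycle on $K$ with coefficients in an orthogonal representation of $\Gamma$, contrary to Delorme's theorem \cite{Delorme}.

Thus $z = du$ with $u$ square-summable. By Theorem \ref{cofill}, there is a set $A$ of at most $C|z|$ edges such that $u$ has sum zero along every closed path avoiding $A$. The same holds for $u_0$, because $u - u_0$ is a cocycle and $X$ is simply connected. By \S \ref{periods}, $z$ is the coboundary of an integral cochain supported in $A$.
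\end{proof}

\section{Questions} \label{questions}

\subsection{Higher dimensions.}
Bader and Sauer \cite{BS2} study groups whose cohomology with unitary coefficients vanishes in all degrees from $1$ to $k$. Our proof turns a $1$-cochain into a representation of a free group, and we know no substitute for this in higher degree.

\medskip
{\em Question. Let such a group have a finite classifying complex. Does the analogue of \eqref{cofilleq} hold in its finite covers, for cochains of every degree from $1$ to $k$?}

\subsection{A converse.}
The inequality \eqref{cofilleq} is a combinatorial statement about the subgroups of $\Gamma$.

\medskip
{\em Question. If the conclusion of Theorem \ref{cofill} holds for $K$, must $\pi_1(K)$ have property {\rm (T)}?}

\subsection{Incommensurable manifolds.}
The constant in Theorem \ref{waist} depends on the base manifold, in particular through the identity \eqref{sos}.

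\medskip
{\em Question. Does one constant serve for all closed quaternionic hyperbolic manifolds of a given dimension at least $8$?}

\end{document}
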